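\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sR}{\mathsf R}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sX}{\mathsf X}
\newcommand{\tp}{\intercal}
\newcommand{\eps}{\varepsilon}
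\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Frob}{Frob}

\title{2-Primary Picard Groups of Hyperelliptic Curves\\ under Many Local Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a fixed finite field of odd order, Gorokhovsky and Liu found the limiting distribution of the 4-rank of the Picard group of a hyperelliptic curve of large genus $g$, subject to finitely many local conditions. We let the conditions grow with $g$. The distribution persists, with error $O(g^{-c})$, under arbitrary splitting conditions at $cg$ points and prescribed ramification at $(2-\eps)\log g$ points. The first range is optimal up to the constant, and the constant 2 in the second is sharp. With $o(g)$ splitting conditions we obtain the distribution of the whole group $2\Pic^0[2^\infty]$. This distribution also holds for $y^2=f(x)$ in almost all short intervals and residue classes that leave only $(\log\deg f)^A$ coefficients of $f$ free.
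\end{abstract}

\section{Introduction}

The heuristics of Cohen and Lenstra \cite{CL} describe the odd part of the class group of a random quadratic field. At the prime 2, genus theory fixes the 2-torsion, and Gerth \cite{Gerth} proposed applying the heuristics to $2\mathrm{Cl}[2^\infty]$ instead. Fouvry and Kl\"uners \cite{FK} confirmed his prediction for the 4-rank, and Smith \cite{Smith} confirmed it for the whole group.

Fix an odd prime power $q$. For a hyperelliptic curve $X\to\PP^1$ over $\F_q$, the corresponding group is
\[
\cG(X)=2\Pic^0(X)(\F_q)[2^\infty].
\]
Its rank is the 4-rank of the Picard group. Gorokhovsky and Liu \cite{GL} determined the limiting distribution of this rank among curves of genus $g$ that are ramified, split and inert at three fixed finite sets $S,S',S''$. Their error term is $O(1/\log\log\log g)$, with a constant depending on the sets. In this paper we ask how many conditions can be imposed before the distribution changes.

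Let $P^{\rm Mat}(b\mid a)$ be the probability that a uniform $a\times a$ matrix over $\F_2$ has corank $b$, and define $P^{\rm Sym}(b\mid a)$ in the same way with symmetric matrices. For $a=\infty$ take the limit. Given a finite abelian 2-group $G$, put $a_0=\infty$ and $a_i=\dim 2^{i-1}G/2^iG$, and define
\[
\mu_q(G)=\prod_{i\ge1}P_i(a_i\mid a_{i-1}),\qquad
P_i=\begin{cases}P^{\rm Sym}&\text{if }q\equiv1\pmod{2^{i+1}},\\ P^{\rm Mat}&\text{otherwise.}\end{cases}
\]
The distribution $P_1(\cdot\mid\infty)$ of the rank is the one found in \cite{GL}.

\begin{theorem}\label{thm:local}
For each $\eps>0$ there is $c=c(q,\eps)>0$ such that the following holds for large $g$. Let $S,S',S''$ be disjoint sets of closed points of $\PP^1_{\F_q}$ of degree at most $g$, with
\[
\sum_{p\in S}\deg p\le g,\qquad \#S\le(2-\eps)\log g,\qquad \ell:=\#(S'\cup S'')\le cg.
\]
Let $X$ be uniform among the hyperelliptic curves of genus $g$ that are ramified at $S$, split at $S'$ and inert at $S''$. In total variation distance, with constants depending only on $q$ and $\eps$:
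\begin{enumerate}
\item[(a)] the law of the 4-rank of $\Pic^0(X)(\F_q)$ is within $O(g^{-c})$ of $P_1(\cdot\mid\infty)$;
\item[(b)] the law of $\cG(X)$ is within $O\big(((\ell+1)/g)^c\big)$ of $\mu_q$.
\end{enumerate}
\end{theorem}

Already for the 4-rank, convergence can fail if $2-\eps$ is replaced by $2+\eps$, or if $cg$ is replaced by a large multiple of $g$ (Proposition~\ref{prop:sharp}).

Far smaller families can be treated if a few are discarded. Write $\cG(f)$ for the group attached to $y^2=f(x)$. Given $j\ge0$ and a monic $D\in\F_q[x]$, put two polynomials of the same degree in the same \emph{class} if their top $j+1$ coefficients agree and they are congruent modulo $D$.

\begin{theorem}\label{thm:short}
There are $A,c>0$, depending only on $q$, with the following property. Suppose that
\[
h:=d-j-\deg D\ge(\log d)^A.
\]
Then for all but a proportion $O_q(h^{-c})$ of the squarefree $f$ of degree $d$, the law of $\cG$ on the squarefree members of the class of $f$ is within $O_q(h^{-c})$ of $\mu_q$.
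\end{theorem}

A class has $q^h$ members, so it is necessary that $h\to\infty$. Taking $D$ fixed and $j=0$ recovers the main theorem of \cite{GL}, including its condition on a second-order class, with error $O(g^{-c})$. Three questions remain open here. We do not obtain convergence in Theorem~\ref{thm:local}(b) when $\ell\asymp g$, we do not treat $h\to\infty$ arbitrarily slowly, and we do not determine the best exponents $c$.

Smith's theorem covers quadratic extensions of number fields without fourth roots of unity. Over $\F_q(x)$, Bae and Jung \cite{BJ} treated 4-ranks of ideal class groups for $q\equiv3\pmod4$. Y.~Liu \cite[Theorem 1.3]{Liu} computed weighted moments of $2\mathrm{Cl}[2^\infty]$ as $q\to\infty$, and these already show the dependence on the 2-adic valuation of $q-1$ that appears in $\mu_q$. Koymans, Pagano and Shusterman \cite{KPS}, followed by Shen \cite{Shen}, have used 2-adic methods at fixed $q$ to prove central nonvanishing for almost all quadratic $L$-functions. We know of no earlier result on the 4-rank in the ranges of Theorems~\ref{thm:local} and~\ref{thm:short}.

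Several ideas in the proof are borrowed. Comparing higher ranks across a product of sets of primes, and taking differences over cubes, is Smith's method. The description of higher R\'edei symbols by Magnus coefficients comes from arithmetic topology \cite{Mor}, and our Hermitian matrix imitates the surgery presentation of an Alexander module. Its reduction modulo 2 is built from the R\'edei matrix and the matrix $C$ of \cite{GL}. Extracting prime factors of prescribed size to reach almost all short intervals follows Matom\"aki and Radziwi\l\l{} \cite{MR}.

\subsection{Outline of the argument}

Both theorems come from varying a few prime factors of $f$ while the others stay fixed.
\begin{enumerate}
\item In Section~\ref{sec:redei} we write Frobenius as a word in local monodromies, and we present $\cG(f)$ by a Hermitian matrix that depends on this word. In the $k$th binary digit of the matrix, we isolate the terms that involve all of $k+1$ given primes.
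\item In Section~\ref{sec:matrices} we study the resulting random matrices. Fixing the bottom digit leaves a small block whose higher digits still matter.
\item In Section~\ref{sec:equi} we show that the isolated terms equidistribute, and deduce that multiplying two largely coprime polynomials by the same random primes gives nearly independent groups with law $\mu_q$. The statement for one polynomial gives Theorem~\ref{thm:local}. The statement for two is the variance estimate behind Theorem~\ref{thm:short}.
\end{enumerate}

\subsection{Notation}
\begin{itemize}
\item Curves are double covers of $\PP^1$, up to isomorphism over $\PP^1$. A \emph{prime} is a monic irreducible $P\in\F_q[x]$, and $|P|=q^{\deg P}$. Distances between laws are in total variation. The constant $c>0$ may change from line to line, and $A_0,A_1,A_2$ are large absolute constants.
\item Let $R=\{(x,y)\in\Z_2^2:x\equiv y\bmod (q-1)/2\}$, with the involution that swaps coordinates. Put $\tau=(0,(q-1)/2)$, so that $R=\Z_2\oplus\Z_2\tau$. The ring $\bar R=R/2R$ is $\F_2\times\F_2$ if $q\equiv3\pmod 4$, and $\F_2[\tau]/(\tau^2)$ otherwise.
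\item We write $M^*$ for the conjugate transpose. A Hermitian matrix over $R$ is a pair $M=(M',M'^\tp)$ with $M'\equiv M'^\tp\bmod(q-1)/2$, and $\coker M$ means the cokernel of $M'$ over $\Z_2$.
\item Let $\cH$ be the group of Hermitian matrices of a given size, and $\cE=\{Y+Y^*\}\supseteq2\cH$ the subgroup of \emph{even} ones. If $q\equiv3\pmod4$ then $\cE=\cH$. Otherwise evenness means that the diagonal is divisible by 2. We put
\[
v\cdot v'=vv'^*+v'v^*,\qquad \cH_1=2\cH,\qquad \cH_k=2^{k-1}\cE\quad(k\ge2).
\]
A Hermitian matrix over $\bar R$ means an element of $\cH/\cH_1$.
\end{itemize}

\section{A 2-adic R\'edei Matrix}\label{sec:redei}

\subsection{Frobenius as a word}

Fix $r$ \emph{colors}, each color $i$ having a degree $d_i$. The \emph{strands} of color $i$ are the elements of $\cB_i=\Z/d_i\Z$, and $\sigma$ adds 1 to each strand. Let $\cC$ be the $\F_q$-variety whose geometric points are the injections $x\colon\bigsqcup\cB_i\to\overline\F_q$, and whose rational points are those with $x_{\sigma a}=x_a^q$. A rational point is thus a tuple of distinct primes $P_i$ of degrees $d_i$, each with a marked root. Fix a rational base point $x^\circ$.

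To vary many tuples at once, let $Y=(Y_i)$ be a tuple of nonempty finite sets, and take the strands of $Y$ to be $\bigsqcup\cB_i\times Y_i$. A \emph{letter} is a pair $\{(a,y),(b,y')\}$ with $a\ne b$, where we require $y=y'$ if $a$ and $b$ have the same color. Each letter defines a hyperplane $x_{a,y}=x_{b,y'}$. Let $\cC_Y$ be the complement of these hyperplanes, again twisted by $\sigma$. For singletons this is $\cC$. A map $Y'\to Y$ induces $\cC_Y\to\cC_{Y'}$, so $x^\circ$ gives compatible base points on all these spaces.

Let $\pi_Y$ be the geometric pro-2 fundamental group of $\cC_Y$, and let $\cF_Y$ be the free pro-2 group on the letters. For singletons we write $\cF$. We normalize generators of inertia by a fixed generator of $\Z_2(1)$.

\begin{lemma}\label{lem:letters}
There are surjections $\cF_Y\to\pi_Y$ that send each letter to a normalized inertia generator of its hyperplane, and such that for each injection $Y'\to Y$, the map $\pi_Y\to\pi_{Y'}$ is induced by deleting the letters not coming from $Y'$.
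\end{lemma}

\begin{proof}
Let $\square$ be the tuple with all entries $\{0,1\}$. For each pair $\{a,b\}$, choose a normalized inertia generator $g_{ab}\in\pi_\square$ for $\{(a,1),(b,1)\}$. Given a letter $\{(a,y),(b,y')\}$ of $Y$, let $Y\to\square$ send $y$ and $y'$ to 1 and everything else to 0, and assign to the letter the image of $g_{ab}$. The induced linear map sends the generic point of the first hyperplane into the second, transversally, and into no other. So the image is a normalized inertia generator. This rule commutes with injections whose image contains $y$ and $y'$, and all other injections kill this inertia group.

By purity \cite[X.3]{SGA1}, restoring hyperplanes divides $\pi_Y$ by the normal closure of their letters. Restoring all of them gives affine space, whose pro-2 fundamental group is trivial. Hence the letters generate the pro-2 group $\pi_Y$ normally, and therefore generate it.
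\end{proof}

Let $x\in\cC_Y(\F_q)$. Conjugate the arithmetic Frobenius $\Frob_x$ by a Haar-random element of $\pi_Y$, and choose a Haar-random preimage in $\cF_Y$ of $\Frob_x\Frob_{x^\circ}^{-1}$. We call it the \emph{random word} of $x$. Factors $\mathbb A^1$ do not affect pro-2 fundamental groups \cite[XIII.4]{SGA1}. So, by the last paragraph of the proof, deleting letters turns the random word of $x$ into the random word of its image in $\cC_{Y'}$. The same holds for the space obtained by restoring a $\sigma$-stable set of hyperplanes.

\subsection{The matrix of a word}

Fix $\lambda\in\F_q^\times$ and consider the curves $y^2=\lambda\prod_a(x-x_a)$ over $\cC$. Assume that the genus $g$ is positive and that some color has odd degree. Later a curve may use only some of the colors. In that case we first delete the letters involving the others.

Let $V=\Z_2^{2g}$ be the Tate module at $x^\circ$, with Weil pairing $J$ and Frobenius $F_0$, so that $F_0^\tp JF_0=qJ$. The space $V/2V$ consists of the even sets of strands, taken modulo complement if $\sum d_i$ is even. The pairing on it counts intersections, and $F_0$ acts by $\sigma$. A letter $l=\{a,b\}$ acts by
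\[
T_l=1+2u_lu_l^\tp J,\qquad u_l\equiv\{a,b\}\pmod2,
\]
after changing the sign of $J$ if necessary. Indeed, on unordered configurations the Picard--Lefschetz formula \cite[XV]{SGA7} gives a transvection that reduces to the transposition of $a$ and $b$, and $T_l$ is its square.

Write the action of $w\in\cF$ as $1+\sX(w)J$. If $w$ is a word of $x$, then $F=(1+\sX(w)J)F_0$ is the Frobenius at $x$, and the 2-part of the Picard group there is $\coker(F-1)$.

Put $Q=V/(2,F_0-1)V$ and $n=\dim Q$, and fix a basis of $Q$. On the dual of $Q$ define forms over $\F_2$ by
\[
\sR(\xi,\xi')=\tfrac12\,\xi^\tp(F^{-1}-1)J^{-1}\xi',\qquad C(\xi,\xi')=\xi^\tp J^{-1}\xi',
\]
using any lifts of $\xi,\xi'$ to $\Z_2$. These depend only on the curve. The first is its R\'edei matrix. Finally, the \emph{type} of a letter is its set of one or two colors.

\begin{proposition}\label{prop:matrix}
There are matrices $M_0,B,G$ over $R$, with $M_0$ Hermitian of size $n$ and $G^*-G=J$, such that
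\[
M(w)=M_0-\tfrac12B\cT B^*,\qquad \cT=(1-\sX G)^{-1}\sX,\quad \sX=\sX(w),
\]
has the following properties.
\begin{enumerate}
\item[(a)] $\coker M(w)\cong2\coker(F-1)$.
\item[(b)] Modulo 2, $B$ is the projection $V/2V\to Q$, and $M(w)\equiv\sR+\tau C$.
\item[(c)] If $l,l'$ range over the letters of two disjoint types, then $(u_l^\tp Gu_{l'})$ reduces modulo 2 to a matrix over $\F_2$ of rank at most $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work first over $\Lambda=\Z_2[[t-1]]$, with maximal ideal $\mathfrak m$ and involution $t\mapsto q/t$. Put $N=(tF_0^{-1}-1)J^{-1}$. Then $\det N$ is nonzero modulo 2, and $\coker(t-F)=\coker(N-\sX)$. Since $tF_0^{-1}$ preserves the skew-Hermitian form $J$, we have $(N^*)^{-1}-N^{-1}=J$. Thus $N=N^*(1+JN)$, where $1+JN$ is invertible.

Choose a basis of $\Lambda^{2g}$ whose first $n$ vectors lift the basis of $Q$ and whose other vectors lie in $\im N$. Let $W$ be the span of the latter, and let $B$ be the projection to the first $n$ coordinates. Transform $N$ by congruence to this basis. Modulo $\mathfrak m$, both $N$ and $N^*$ have image $W$. So the block $N_{11}$ is invertible and the other three blocks vanish modulo $\mathfrak m$. With $N'=N_{00}-N_{01}N_{11}^{-1}N_{10}$, we get $\im N=\im N'\oplus W$.

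Choose $K$ with $K-K^*=J$. The matrix $N^{-1}+K$ is Hermitian. Its last $2g-n$ columns are integral because $W\subseteq\im N$, and hence so are its last $2g-n$ rows. Its remaining block is the inverse of $H_0=N'(1+K_{00}N')^{-1}$. Therefore $H_0$ is Hermitian, $\im H_0=\im N'$, and
\[
G=N^{-1}-B^*H_0^{-1}B
\]
is integral with $G^*-G=J$. Now
\[
(1-\sX G)^{-1}(N-\sX)=(1-\cT B^*H_0^{-1}B)N.
\]
The right side has image $\im H\oplus W$, where $H=H_0-B\cT B^*$. Hence $\coker(t-F)\cong\coker H$. Moreover $H\equiv B(N-\sX)B^*\pmod{\mathfrak m^2}$.

Specialize by $t\mapsto(1,q)=1+2\tau$. This respects the involutions and sends $\mathfrak m$ into $2R$. With $M_0=H_0/2$ we obtain (a) and (b).

For letters of disjoint types, $u_l^\tp JF_0^iu_{l'}$ is even for all $i$. So $u_l^\tp N^{-1}u_{l'}$ vanishes in $\F_2((t-1))$, and over that field $(u_l^\tp Gu_{l'})$ has rank at most $n$. Specializing at $t=1$ proves (c).
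\end{proof}

\subsection{The matrix modulo 2}

Order the colors, and for $i<j$ define the \emph{symbol} $\epsilon_{ij}=\epsilon_{ji}\in\F_2$ by $(P_i/P_j)=(-1)^{\epsilon_{ij}}$.

\begin{lemma}\label{lem:mod2}
The image $v_{ij}\in Q$ of $\{a,b\}$ depends only on the colors $i,j$ of $a,b$, and $v_{ii}=0$. Fix a color $0$ and a color $p\ne0$ of odd degree. The vectors $v_{i0}$ with $i\ne0$ form a basis of $Q$, after omitting $i=p$ if $\sum d_i$ is even. In this basis $C_{ij}=d_id_j$ for $i\ne j$, $C_{ii}=0$, and
\[
\sR=\sR^\circ+\sum_{i<j}\epsilon_{ij}v_{ij}v_{ij}^\tp,
\]
where $\sR^\circ$ depends only on the degrees and on $\lambda$.
\end{lemma}

\begin{proof}
The sets $\{a,\sigma a\}$ all have the same class in the coinvariants. This class is killed by every $d_i$, so it is zero. Thus $Q$ is the space of even sets of colors, with the one relation $\sum d_iv_{i0}=0$ if $\sum d_i$ is even. Counting intersections gives $C$.

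By Proposition~\ref{prop:matrix}, each letter of type $\{i,j\}$ adds $v_{ij}v_{ij}^\tp$ to $M(w)$ modulo 2. The parity of the number of such letters is the Kummer character of the resultant $\prod_{a\in\cB_i,b\in\cB_j}(x_b-x_a)$. On $\Frob_x$ this character takes the value $\epsilon_{ij}$.
\end{proof}

\subsection{Higher digits}

Let $w=l_1\cdots l_p$ be a positive word. Let $\sU$ have columns $u_\mu=u_{l_\mu}$, put $\sV=B\sU$, with columns $v_\mu$, and define
\[
L_{\mu\nu}=u_\mu^\tp Gu_\nu+1_{\mu<\nu}\,u_\mu^\tp Ju_\nu.
\]
Since $G^*-G=J$, the matrix $L$ is Hermitian. Multiplying out the $T_{l_\mu}$ gives $\cT=2\sU(1-2L)^{-1}\sU^\tp$, so
\begin{equation}\label{eq:series}
M(w)=M_0-\sum_{s\ge1}2^{s-1}\sV L^{s-1}\sV^*.
\end{equation}
In particular $M(w)$ is Hermitian, and
\begin{equation}\label{eq:first}
M(w)\equiv M_0-\sum_\mu(1+2L_{\mu\mu})v_\mu v_\mu^*\pmod{\cH_2}.
\end{equation}

Every sum over positions below is a linear combination of counts of subsequences of $w$. These counts are Magnus coefficients, so they extend continuously to $\cF$. Since positive words are dense in $\cF$, it is enough to verify identities for them.

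For a strand $a$, let $\cF_a$ be the closed subgroup generated by the letters joining $a$ to a strand of another color.

\begin{proposition}\label{prop:structure}
Let $k\ge1$, let $I$ be a set of $k+1$ colors, and let $a$ be a strand of color $j\in I$. Put $E=\exp((2^kr)^{A_0})$. There are continuous functions $\phi_i$ $(i\in I)$ on $\cF$, each taking at most $E$ values, and a continuous $\Theta\colon\cF\to\cH/\cH_{k+1}$, such that:
\begin{enumerate}
\item[(a)] $\phi_i$ is unchanged by deleting the letters that involve color $i$;
\item[(b)] $M-\Theta\bmod\cH_{k+1}$ is a function of $(\phi_i)_{i\in I}$;
\item[(c)] $\Theta$ is unchanged by deleting the letters of type $\{j\}$;
\item[(d)] for each $w_1\in\cF$, the function $w_0\mapsto\Theta(w_0w_1)$ on $\cF_a$ factors through a group of order at most $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Divide $\sV$ and $L$ into blocks according to type. For disjoint types $e,e'$, Proposition~\ref{prop:matrix}(c) gives $L_{ee'}=K_{ee'}+2L'_{ee'}$. Here $K_{ee'}$ is a product of a matrix with $r$ columns and a matrix with $r$ rows, whose entries depend only on the letter at the position. We arrange that $K_{e'e}=K_{ee'}^*$.

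Then \eqref{eq:series} becomes a sum over \emph{patterns}. A pattern is a sequence of types $e_1,\dots,e_s$ in which each disjoint consecutive pair is marked as a \emph{cut} (use $K$) or a \emph{jump} (use $2L'$). Its \emph{weight} is $s$ plus the number of jumps. A pattern of weight $\omega$ contributes a multiple of $2^{\omega-1}$, and its reverse contributes the adjoint. So modulo $\cH_{k+1}=2^k\cE$ we can discard the weights above $k+1$, and any pair of distinct mutually reversed patterns of weight $k+1$.

The cuts divide a pattern into \emph{segments}, and its term is a product of matrices of size at most $r$, one for each segment. Group the segments by their weight, their end types, the types beyond the adjacent cuts, and the set $I'$ of colors of $I$ that they contain. Sum the matrices in each group modulo $2^{k+1}$, and let $\phi_i$ list the sums with $i\notin I'$. This list has $2^{O(k)}r^{O(1)}$ bits and satisfies (a). The $\phi_i$ determine the total contribution of the patterns in which no segment contains $I$. Let $\Theta$ be the contribution of the others, so that (b) holds.

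A segment of weight $\omega$ contains at most $\omega+1$ colors. Call an uncut pattern of weight $k$ containing $I$ a \emph{tree}. Its types are two-element subsets of $I$, and each type consists of new colors except for one shared with its predecessor, if they meet. Besides trees, only palindromes of weight $k+1$ contribute to $\Theta$.

For $k=1$ it follows that $\Theta$ is the contribution of the letters of type $I$ to \eqref{eq:first}. This is a homomorphism, so (c) and (d) hold.

Let $k\ge2$. A contributing palindrome is uncut, and its first half shows that it has at most $k/2+2$ colors. Hence $k=2$ and it is $(e,e',e)$, where $(e,e')$ is a tree. With $\Xi=\sV_eL_{ee'}$, its term is $4\Xi\Xi^*\equiv4(\Xi\mathbf 1)(\Xi\mathbf 1)^*\pmod{4\cE}$. Trees themselves pair off under reversal. Consequently $\Theta$ is determined by the following data modulo 2: for given first and last types $e,e'$, the sum over trees with the power of 2 removed, ending in either $\sV_{e'}^*$ or the vector $\mathbf 1$. This proves (c).

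For (d), work over $\bar R[\eta_i:i\in I]/(\eta_i^2)$ and write $\eta_e=\prod_{i\in e}\eta_i$. For positions $\mu,\nu$ whose types $e,e'$ are two-element subsets of $I$, put
\[
\cM_{\mu\nu}=\begin{cases}L_{\mu\nu}\eta_{e'\setminus e}&\text{if }\#(e\cap e')=1,\\ L'_{\mu\nu}\eta_{e'}&\text{if }e\cap e'=\varnothing,\\ 0&\text{if }e=e'.\end{cases}
\]
Each of the $r^{O(1)}$ entries of our data is the coefficient of $\eta_I$ in an expression $\alpha(1-\cM)^{-1}\alpha'$, where $\alpha$ includes the factor $\eta_e$ for the first type $e$.

We may take $w_0,w_1$ positive. Call the positions of $w_0w_1$ inside $w_0$ \emph{new}, and for a new position $\mu$ with letter $\{a,b\}$ let $i(\mu)$ be the color of $b$. Expand the expression as a sum over paths and break each path at its new positions. The result is a constant plus $\alpha_1(1-\cM')^{-1}\alpha_1'$, with indices running over new positions. New positions precede all others, so the entries of $\alpha_1$ and $\alpha_1'$ depend only on the letter.

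A path that reaches $\mu$ already carries $\eta_j\eta_{i(\mu)}$, so $\cM'_{\mu\nu}$ matters only modulo $(\eta_j,\eta_{i(\mu)})$. Modulo $\eta_j$ it counts paths all of whose types contain $j$. The first step of such a path goes from $\{a,b\}$, of type $\{j,i\}$, to a letter $l'$ of type $\{j,i'\}$ with $i'\ne i$. Fix $b_0\in\cB_i$. Since $u_{ab}\equiv u_{ab_0}+u_{b_0b}$, Proposition~\ref{prop:matrix}(c) shows that $(u_{ab}^\tp Gu_{l'})_{b,l'}$ has rank at most $r+1$ modulo 2. Also $u_{ab}^\tp Ju_{l'}\equiv1_{a\in l'}$. We may therefore replace $\cM'$ by
\[
\cM^<+ZZ',\qquad \cM^<_{\mu\nu}=1_{\mu<\nu}\,\eta_{i(\nu)},
\]
where $Z$ has $r^{O(1)}$ columns and the entries of $Z,Z'$ depend only on the letter.

Our data are now determined by $r^{O(1)}$ quantities $\beta(1-\cM^<)^{-1}\beta'$, where $\beta,\beta'$ are functions of the letter. Each is the upper right entry of the image of $w_0$ under the homomorphism
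\[
l\longmapsto\begin{pmatrix}1&\beta(l)&\beta(l)\beta'(l)\\0&1+\eta_{i(l)}&\eta_{i(l)}\beta'(l)\\0&0&1\end{pmatrix},
\]
where letters whose type is not contained in $I$ map to 1. Its target is a 2-group of order $\exp(2^{O(k)})$. This proves (d).
\end{proof}

Next we find words that translate the $k$th digit. Let $l_s=\{a,b_s\}$ for $1\le s\le k$, where $a,b_1,\dots,b_k$ have distinct colors. Put $u_s=u_{l_s}$ and $v_s=Bu_s$. With $[x,y]=xyx^{-1}y^{-1}$, define $z_1=l_1^2$, $z_2=[l_1,l_2]$ and $z_k=[l_k,z_{k-1}]$ for $k\ge3$.

\begin{lemma}\label{lem:shift}
For every $w\in\cF$, the difference $M(z_kw)-M(w)$ is congruent modulo $\cH_{k+1}$ to
\[
2v_1v_1^*\quad(k=1),\qquad 2(v_1\cdot v_2+v_1\cdot v_1+v_2\cdot v_2)\quad(k=2),\qquad 2^{k-1}v_k\cdot(v_1+v_2)\quad(k\ge3).
\]
\end{lemma}

\begin{proof}
The case $k=1$ follows from \eqref{eq:first}. Put $S_2=u_1\cdot u_2+u_1\cdot u_1+u_2\cdot u_2$ and $S_k=u_k\cdot(u_1+u_2)$ for $k\ge3$. We claim that $\sX(z_k)\equiv2^kS_k$ modulo matrices of the form $2^{k+1}(Y+Y^\tp)+2^{k+2}Y'$ over $\Z_2$.

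All $u_s^\tp Ju_{s'}$ with $s\ne s'$ are odd. With $\omega=u_1^\tp Ju_2$ and $u'=u_2+2\omega u_1$, we compute
\[
\sX(z_2)=2u'u'^\tp-2u_2u_2^\tp-8\omega^2u'u_2^\tp,
\]
which gives the claim for $k=2$. For $k\ge2$ and $T=T_{l_{k+1}}$ we have $\sX(z_{k+1})\equiv T\sX(z_k)T^\tp-\sX(z_k)\pmod{2^{2k+1}}$. Writing $u=u_{k+1}$,
\[
Tv\cdot Tv'-v\cdot v'\equiv2(u^\tp Jv)\,u\cdot v'+2(u^\tp Jv')\,u\cdot v
\]
modulo matrices $4(Y+Y^\tp)$. The claim follows by induction.

Now put $\sX_1=\sX(w)$ and $U=(1-\sX_1G)^{-1}$. The resolvent identity gives
\[
\cT(z_kw)-\cT(w)=U\,\sX(z_k)\,(1+J\sX_1)\big(1-G\sX(z_kw)\big)^{-1}.
\]
Since $G^*=G+J$ and $\sX_1$ is symmetric modulo 4, the product of the last two factors is $U^*$ modulo 4. As $U\equiv1\pmod2$, this Hermitian difference is $2^kS_k$ modulo $2^{k+1}\cE$.
\end{proof}

\section{Random Hermitian Matrices}\label{sec:matrices}

\subsection{The limiting distribution}

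\begin{lemma}\label{lem:haar}
The cokernel of a Haar-random Hermitian $n\times n$ matrix over $R$ has law within $O(2^{-n})$ of $\mu_q$. Moreover $\mu_q\{G:|G|\ge2^k\}=O(2^{-ck})$.
\end{lemma}

\begin{proof}
Let $M'$ be Haar-random subject to $M'\equiv M'^\tp\pmod{2^s}$. Its reduction is uniform symmetric if $s\ge1$, and uniform if $s=0$. Condition on the reduction and eliminate a maximal invertible block, by congruence if $s\ge1$. Half the Schur complement has cokernel $2\coker M'$, and it is Haar-random subject to symmetry modulo $2^{\max(s-1,0)}$. Iterating gives the product defining $\mu_q$, with $a_0=n$. The first factor is within $O(2^{-n})$ of its limit by \cite[Theorems 1.1 and 4.1]{FG}.

Finally, $P_i(0\mid a)\ge1/4$ and $P_i(b\mid a)\le2^{1-b}$. For small $c$ this gives $\sup_{i,a}\sum_{b\ge1}P_i(b\mid a)2^{cb}<1$, so $\sum_G\mu_q(G)|G|^c<\infty$.
\end{proof}

\begin{lemma}\label{lem:diag}
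The sum of a fixed $s\times s$ matrix over $\F_2$ and a uniform diagonal matrix has corank at least $s/2+u$ with probability at most $\exp(-2u^2/s)$.
\end{lemma}

\begin{proof}
The kernels of $M$ and $M+1$ meet trivially, so the mean corank is at most $s/2$. Each diagonal entry changes the corank by at most 1. Apply McDiarmid's inequality.
\end{proof}

\subsection{Passing to a small block}

A \emph{splitting} of a Hermitian matrix $\bar M$ over $\bar R$ is an invertible $U$ over $R$ with $U\bar MU^*=M_{00}\oplus M_{11}$ and $M_{11}$ invertible. Let $\rho$ be the size of $M_{00}$, and write $Uv=(\pi v,v_1)$, so that $\pi$ maps onto $R^\rho$. Call $v$ \emph{admissible} if $v_1^*M_{11}^{-1}v_1$ is even as a $1\times1$ matrix. This depends only on $v$ modulo 2, and it defines a subgroup of index at most 2. For a lift $M\in\cH$ of $\bar M$, let $M_\pi$ be the Schur complement of the invertible block in $UMU^*$. It has the same cokernel as $M$.

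\begin{lemma}\label{lem:schur}
\begin{enumerate}
\item[(a)] If $S$ is Haar-random in $\cH_k$, then $(M+S)_\pi$ is Haar-random in $M_\pi+\cH_k$.
\item[(b)] We have $(M+S)_\pi\equiv M_\pi+\pi S\pi^*\pmod{\cH_{k+1}}$ if $k=1$ and $S\in\cH_1$, or if $k\ge2$ and $S=2^{k-1}v\cdot v'$ with $v,v'$ admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The off-diagonal blocks of $UMU^*$ are divisible by 2. So the correction term in the Schur complement lies in $4\cH\subseteq\cH_2$, which settles $k=1$.

For $k\ge2$, write $USU^*=2^{k-1}S'$. Modulo $2^k\cE$, the correction term changes by $2^{2k-2}S'_{01}\Gamma S'^*_{01}$, where $\Gamma$ is the inverse of the new invertible block. This always lies in $\cH_k$, so (a) follows by varying $S'_{00}$ last. In case (b) we have $S'_{01}=(\pi v)v_1'^*+(\pi v')v_1^*$, and admissibility makes $S'_{01}\Gamma S'^*_{01}$ even.
\end{proof}

\subsection{Adding a few random rows}

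Let $\cP\subseteq\cN$ be finite sets disjoint from $\cI=\{0,\dots,m\}$. Index a standard basis $e_i$ by $\cN\cup\{1,\dots,m\}$, and put $e_0=0$ and $v_{ij}=e_i+e_j$. Consider
\[
\bar M=\sR+\tau C=\bar M^\circ+\sum\epsilon_{ij}v_{ij}v_{ij}^\tp.
\]
Here $\bar M^\circ$ is a fixed Hermitian matrix over $\bar R$, the sum runs over pairs that meet $\cI$, and the $\epsilon_{ij}$ are independent and uniform. Call $\epsilon_{ij}$ \emph{private} if $i$ or $j$ lies in $\cP$, and \emph{shared} otherwise. The \emph{defect} $\delta$ is the corank of the $\cN\times\cN$ block $\sR_\cN$.

\begin{proposition}\label{prop:base}
Suppose that $C_\cN$ has rank at least $A_1(m+\#(\cN\setminus\cP))$, and put $\eta=2^{-cm}+\PP[\delta>m/100]$.
\begin{enumerate}
\item[(a)] Let $M\in\cH$ be a Haar-random lift of $\bar M$. Up to an error $O(\eta)$ in the joint law, $\coker M$ has law $\mu_q$ and is independent of the shared symbols.
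\item[(b)] There is a splitting, chosen using $\bar M$ and independent randomness, with the following property. Let $\cV\subseteq\langle e_1,\dots,e_m\rangle_{\F_2}$ have dimension at least $m/3$ and depend only on the shared symbols. With probability $1-O(\eta)$, we have $\rho\le m/100$ and $\pi$ maps the admissible vectors of $\cV$ onto $\bar R^\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
The matrices $v_{ij}v_{ij}^\tp$ form a basis of the symmetric matrices over $\F_2$ whose $\cN$-block is diagonal. Write $\bar M=\left(\begin{smallmatrix}M_\cN&Z\\Z^*&M_\cI\end{smallmatrix}\right)$. By Lemma~\ref{lem:diag}, at a cost $O(\eta)$ we may fix $M_\cN$ with $\delta\le m/100$ and with $\sR_\cN+C_\cN$ of rank at least $\#\cN/3$.

Choose $U$ with $UM_\cN U^*=M_1\oplus M_\delta$, where $M_1$ is invertible and $M_\delta$ is a $\delta\times\delta$ matrix with nilpotent entries. Put $\Gamma=U^*(M_1^{-1}\oplus0)U$. Block elimination, which fixes $e_1,\dots,e_m$, transforms $\bar M$ into
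\[
M_1\oplus\begin{pmatrix}M_\delta&Z_0\\Z_0^*&W\end{pmatrix},\qquad W=M_\cI-Z^*\Gamma Z,
\]
where $Z_0$ consists of the last $\delta$ rows of $UZ$.

\emph{Step 1: $W$ is nearly uniform in its coset of $\cE$.} Apply the three nonzero functionals $\bar R\to\F_2$ to the entries of the inverse of an invertible matrix $\sR'+\tau C'$. For either ring $\bar R$, the results have the ranks of $\sR'$, $C'$ and $\sR'+C'$. Replacing $M_\delta$ by the identity changes ranks by $O(\delta)$. Hence each nonzero functional, applied to the $\cP\times\cP$ block of $\Gamma$, gives rank at least $100m$, provided $A_1$ is large.

Condition on the shared symbols. The vectors $z_i=(\epsilon_{pi})_{p\in\cP}$ for $1\le i\le m$ are still independent and uniform, because the symbols $\epsilon_{p0}$ absorb the conditioning on $M_\cN$. Let $\zeta_i$ consist of $W_{ii}$ and the $i$th column of $Z_0$. It is a function of $z_i$ with at most $2\cdot4^\delta$ values. For $j<i$, the entry $W_{ji}$ is $z_j^\tp\Gamma z_i$ plus a function of $z_j$ and a function of $z_i$.

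If $b$ is a bilinear form of rank $s$ over $\F_2$ and $|\alpha|,|\alpha'|\le1$, then Cauchy--Schwarz gives $|\E\,\alpha(z)\alpha'(z')(-1)^{b(z,z')}|\le2^{-s/2}$. So every nontrivial character of $(W_{ji})_{j<i}$ has correlation at most $2^{-50m}$ with any product of a bounded function of $(z_j)_{j<i}$ and one of $z_i$. Sum over the at most $4^m$ characters and the values of $\zeta_i$. Up to an error $2^{-40m}$, the column $(W_{ji})_{j<i}$ is then uniform and independent of $((z_j)_{j<i},\zeta_i)$. Doing this for each $i$, we may take the entries above the diagonal to be uniform and independent of all the $\zeta_i$.

If $q\equiv3\pmod4$, then $W_{ii}$ is a quadratic polynomial in $z_i$ whose polarization has rank at least $100m$. It is therefore also uniform given $Z_0$, up to the same error. In both cases we may assume that, given the shared symbols, $Z_0$ and the coset $W+\cE$, the matrix $W$ is uniform in that coset.

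\emph{Step 2: removing the defect.} Before conditioning on the shared symbols, $Z_0$ is uniform modulo each maximal ideal of $\bar R$, and the diagonal of $W$ is uniform given $Z$. So with probability $1-O(2^{\delta-m})$, a change of basis of $\bar R^m$ depending only on $Z_0$ makes $Z_0=(1\ \ 0)$. The block $\left(\begin{smallmatrix}M_\delta&1\\1&W_{11}\end{smallmatrix}\right)$ is then invertible.

Eliminate this block, and condition on $W_{11}$ and $W_{12}$. What remains is a matrix $W'$ of size $m-\delta$, uniform in the coset $W_{22}+\cE$. If $q\equiv1\pmod4$, then with probability $1-O(2^{\delta-m})$ this coset is $\xi\xi^*+\cE$ for a unimodular vector $\xi$. All such cosets are congruent, and their complement has measure $2^{\delta-m}$. Part (a) follows from Lemmas~\ref{lem:schur}(a) and~\ref{lem:haar}.

\emph{Step 3: the splitting.} Choose uniformly a basis in which $W'=W_0\oplus W_1$, with $W_1$ invertible, even and of maximal size. This defines a splitting of $\bar M$. The size $\rho$ of $W_0$ exceeds the corank by at most 2, so $\rho\le m/100$ with probability $1-O(2^{-cm})$.

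The vectors of $\cV$ whose first $\delta$ coordinates vanish in the basis of Step 2 form a subspace of codimension at most $2\delta$. They lie in the summand $W'$, so they are admissible. Choose at least $m/4$ of them that extend to a basis of $\bar R^{m-\delta}$, together with $\xi$ when it is present. The law of $W'$ is invariant under the stabilizer of $\xi$, or under the whole general linear group if $q\equiv3\pmod4$. Given $\rho$ and $\pi\xi$, the map $\pi$ on this summand is therefore a uniform surjection with that value at $\xi$. The images of our vectors fail to span $\bar R^\rho$ over $\F_2$ with probability $O(2^{2\rho-m/4})$.
\end{proof}

\section{Equidistribution of Frobenius Words}\label{sec:equi}

In the first three subsections we use the following setting, with $d$ large. There are $r$ colors and a set $\Sigma$ of further primes, of total degree at most $d^2$ altogether. The colors in a set $\cJ$ have distinct degrees, and the others are fixed distinct primes outside $\Sigma$. For $i\in\cJ$, let $Y_i$ be the set of primes of degree $d_i$ that are neither fixed nor in $\Sigma$, and choose $P_i\in Y_i$ uniformly and independently. Let $\Omega$ be an event prescribing $(\prod_{i\in\cJ}P_i/P)$ for every $P\in\Sigma$.

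\subsection{Legendre symbols under many conditions}

\begin{lemma}\label{lem:symbols}
Suppose that $d_i\ge e\ge A_2(r^2+\log d)$ for $i\in\cJ$, and that $\Delta:=\sum_{i\in\cJ}d_i\ge A_2\#\Sigma$. Then $\PP[\Omega]=2^{-\#\Sigma}(1+O(q^{-ce}))$. Given $\Omega$, the symbols $\epsilon_{ij}$ for pairs meeting $\cJ$ are within $O(q^{-ce})$ of independent and uniform.
\end{lemma}

\begin{proof}
By Weil's bound, a quadratic character with nonconstant conductor of degree at most $2d^2$ has mean at most $q^{-d_i/4}$ on $Y_i$. By reciprocity, $(P_i/P_j)$ and $(P_j/P_i)$ differ by a constant. Expanding in characters, we must bound the means of
\[
\prod_{i\in\cJ}\chi(P_i)\prod_{ij\in\Gamma}(P_i/P_j),
\]
where $\chi$ has conductor supported on $\Sigma$ and $\Gamma$ is a graph whose edges meet $\cJ$. If $\chi=1$ and $\Gamma$ is nonempty, averaging over one prime gives $q^{-e/4}$. There are at most $2^{r^2}$ such terms. It suffices to prove the bound $2^rq^{-\Delta/64}$ for each of the at most $2^{r^2+\#\Sigma}$ terms with $\chi\ne1$.

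Give the edges of $\Gamma$ inside $\cJ$ nonnegative weights of maximal sum, subject to the weights at each vertex $i$ adding up to at most $d_i$. The saturated vertices meet every such edge. If the sum is at most $\Delta/4$, the unsaturated vertices form an independent set with $\sum d_i\ge\Delta/2$. Averaging over their primes gives $q^{-\Delta/8}$.

Otherwise there is a partition $\cJ=\cJ_1\sqcup\cJ_2$ whose crossing edges have weight at least $\Delta/8$. Any set of vertices meeting all crossing edges then has $\sum d_i\ge\Delta/8$. Apply Cauchy--Schwarz to duplicate the primes in $\cJ_2$, and let $T\subseteq\cJ_2$ be the set on which the two copies agree. A given $T$ has probability at most $\prod_{j\in T}q^{-d_j/4}$. Each $i\in\cJ_1$ with a neighbor in $\cJ_2\setminus T$ contributes a factor $q^{-d_i/4}$. These $i$, together with $T$, meet all crossing edges. So the square of the mean is at most $2^rq^{-\Delta/32}$.
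\end{proof}

\subsection{Equidistribution of higher digits}

We need a form of the Chebotarev theorem for quotients of a geometric fundamental group that need not be stable under Frobenius. Let $Y'$ be a tuple of sets of size at most 2. Fix a color $j$, an element $y\in Y'_j$ and a strand $a\in\cB_j\times\{y\}$. Let $x\in\cC_{Y'}(\F_q)$ have fixed distinct coordinates outside $\cB_j\times\{y\}$. Let $x_a$ be a uniform root of a uniform prime of degree $e=d_j$, with $O(d^2)$ primes excluded.

\begin{lemma}\label{lem:cheb}
Let $\Phi$ be a continuous function on $\cF_{Y'}$ with $|\Phi|\le1$, unchanged by deleting the letters contained in $\cB_j\times\{y\}$. Suppose that for every $w_1$, the function $w_0\mapsto\Phi(w_0w_1)$ on $\cF_a$ has Haar mean zero and factors through a group of order at most $E$. Then the random word $w$ of $x$ satisfies $\E\,\Phi(w)=O(Ed^4q^{-e/2})$.
\end{lemma}

\begin{proof}
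Restore the hyperplanes of the deleted letters, obtaining a space $\cC'$ with geometric pro-2 group $\pi'$. The fiber of $\cC'$ over the fixed coordinates is the Weil restriction from $\F_{q^e}$ of a line $U$ with $O(d^2)$ punctures. At a cost $O(d^4q^{-e/2})$ we may take $x_a$ uniform in $U(\F_{q^e})$.

Let $\pi$ be the geometric pro-2 group of $U$. The arithmetic group of the fiber is generated by $\pi^{\Z/e\Z}$ and an element $\varphi$ that shifts the factors and acts on each by a Frobenius lift $\varphi_U$. Let the factor numbered 0 belong to $a$. Conjugate $\Frob_x$ by a Haar-random $(g_i)\in\pi^{\Z/e\Z}$, and write the result as $(h_i)\varphi$. The $h_i$ with $i\ne0$ are independent Haar elements, independent of $(x,g_0)$. Taking the $e$th power shows that
\[
h_0=w_0h',\qquad w_0=g_0\Frob_{x_a}g_0^{-1}\varphi_U^{-e},
\]
where $h'$ depends only on the $h_i$ with $i\ne0$. Condition on these, and on a Haar-random path from $x^\circ$ to the fiber. The image of $w$ in $\pi'$ is then $\iota(w_0)$ times a fixed element, where $\iota\colon\pi\to\pi'$ comes from the factor 0.

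Forgetting the strand $a$ defines a family of punctured lines over the dense open set where the punctures are distinct. Its pro-2 homotopy sequence is exact \cite[XIII.4]{SGA1}, so $\iota(\pi)$ is normal. It therefore contains the letters involving $a$. Choose preimages of these letters in $\pi$. They are dual to the Kummer characters of the functions $x_a-x_b$, so they generate $\pi$ freely. This identifies $\pi$ with $\cF_a$, and we may write $w=w_0w_1$ with $w_1$ independent of $w_0$.

By Fourier inversion on the finite quotient, it is enough to show that $\|\E\,\varrho(w_0)\|=O(d^2q^{-e/2})$ for every nontrivial irreducible unitary representation $\varrho$ of $\pi$. By Schur's lemma, the average over $g_0$ vanishes unless $\varrho$ is isomorphic to its conjugate by $\varphi_U^e$. In that case $\varrho$ extends to a representation $\tilde\varrho$ of $\pi_1(U_{\F_{q^e}})$ with finite image, and the average is
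\[
\frac{\operatorname{tr}\tilde\varrho(\Frob_{x_a})}{\dim\varrho}\,\tilde\varrho(\varphi_U^e)^{-1}.
\]
This representation is tame, geometrically irreducible and geometrically nontrivial. By Weil's theorem, the sum of its traces over $U(\F_{q^e})$ is $O(d^2q^{e/2}\dim\varrho)$.
\end{proof}

\subsection{Distribution in subfamilies}

Now take $\cJ=\cI=\{0,\dots,m\}$ and put $\Pi=P_0\cdots P_m$. Let the fixed colors be the prime factors of two squarefree polynomials $f_1,f_2$, and suppose that they have $s$ prime factors in common. For the curve of $\Pi f_\nu$, use a basis from Lemma~\ref{lem:mod2} with $p\notin\cI$. Let the defect $\delta_\nu$ be the corank of the block of $\sR$ indexed by colors outside $\cI$.

\begin{theorem}\label{thm:twist}
Suppose that $d_i\ge2^m(r^{A_0}+\#\Sigma+\log d)$ for $i\in\cI$, and that each $f_\nu$ has at least $2A_1(m+s)$ prime factors of odd degree. Given $\Omega$, the law of $(\cG(\Pi f_1),\cG(\Pi f_2))$ is within
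\[
O\big(2^{-cm}+m\,\PP[\max_\nu\delta_\nu>m/100\mid\Omega]\big)
\]
of $\mu_q\otimes\mu_q$. The corresponding statement holds for a single polynomial $f_1$, with $s=0$.
\end{theorem}

\begin{proof}
We treat the pair; for one polynomial, omit the second matrix throughout. We may assume that $m$ is large. Put $N=\lfloor m/(10A_0)\rfloor$.

Let $Y_i$ be a singleton for each fixed color. Marking a uniformly random root of every prime in every $Y_i$ gives one rational point of $\cC_Y$. Take its random word. For each $y\in\prod Y_i$, deleting letters gives a word $w(y)\in\cF$, and hence a pair $M=(M^{(1)},M^{(2)})$ of matrices whose cokernels are the two groups. Once the letters involving color $i$ are deleted, $w(y)$ does not depend on $y_i$.

\emph{Step 1: invariance of each digit.} Let $k\le N$. Take $z_k$ as in Lemma~\ref{lem:shift}, with set of colors $I\subseteq\cI$ and with $a$ of color $j$. Let $\Delta$ be the resulting translation of the pair $M$. Apply Proposition~\ref{prop:structure} to both matrices. Deleting any color of $I$ kills $z_k$, so $\phi_i(z_kw)=\phi_i(w)$ and hence $\Theta(z_kw)=\Theta(w)+\Delta$.

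Append the symbols of $\Pi/P_j$ at $\Sigma$ to $\phi_j$, and those of $P_j$ to some other $\phi_i$. Then $\phi=(\phi_i)$ determines whether $\Omega$ holds, and each $\phi_i$ still does not depend on $y_i$.

Let $\psi$ be a character with $\psi(\Delta)\ne1$, and let $\phi^\circ$ be a value of $\phi$. Cauchy--Schwarz in each variable of $I$, that is, the box norm inequality \cite{BNS,Gowers}, gives
\[
\big|\E\,1_{\phi=\phi^\circ}\psi(\Theta)\big|^{2^{k+1}}\le\E\prod_{\omega\in\{0,1\}^I}\psi\big(\Theta(w(y^\omega))\big)^{(-1)^{|\omega|}}.
\]
Here $y_i^0,y_i^1$ are independent for $i\in I$, and both copies agree outside $I$. Discard the negligible event that $y_i^0=y_i^1$ for some $i\in I$. By Lemma~\ref{lem:letters}, the product is then a fixed function $\Phi$ of the random word of this cube.

We apply Lemma~\ref{lem:cheb} to the prime $y_j^0$. Parts (c) and (d) of Proposition~\ref{prop:structure} give the invariance under deletion and a quotient of order at most $E^{2^{k+2}}$. The copy of $z_k$ on the strands of $y^0$ lies in $\cF_a$, and it becomes trivial at every vertex $\omega\ne0$. Left multiplication by it multiplies $\Phi$ by $\psi(\Delta)$, so the Haar mean is zero. Thus
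\[
\big|\E\,1_{\phi=\phi^\circ}\psi(\Theta)\big|\ll E^2d\,q^{-2^{-k-2}\min_{i\in\cI}d_i}.
\]
Sum over $\psi$ and over the at most $4^{\#\Sigma}E^{2k+2}$ values $\phi^\circ$, and divide by $\PP[\Omega]\gg2^{-\#\Sigma}$. Since $\log E\le2^{m/10}r^{A_0}$, translation by $\Delta$ changes the conditional law of $M\bmod\cH_{k+1}$ by at most $\exp(-2^{m/2}r)$.

Split $\{1,\dots,m\}$ into two halves, and let $\cV_1,\cV_2$ be spanned by the $v_{ij}$ with $i,j$ in the respective half. Let $\mathcal D_k\subseteq(\cH_k/\cH_{k+1})^2$ be generated by the following translations, applied to both matrices at once:
\[
2vv^*\quad(k=1),\qquad 2^{k-1}v\cdot v'\quad(k\ge2),\qquad v\in\cV_1,\ v'\in\cV_2.
\]
These are sums of translations $\Delta$. For $k=2$, add the four translations given by two choices of $b_1$ and two of $b_2$. As $\mathcal D_k$ lies in an $\F_2$-space of dimension $O(r^2)$, the law of $M\bmod\cH_{k+1}$ is within $O(2^{-m})$ of its average over $\mathcal D_k$.

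\emph{Step 2: the bottom digit.} By Lemma~\ref{lem:symbols}, we may take the symbols meeting $\cI$ to be uniform given $\Omega$. Consider $M^{(\nu)}$, and condition on the symbols of its omitted color $p$, if there is one. By Lemma~\ref{lem:mod2}, its reduction satisfies the hypothesis of Proposition~\ref{prop:base}, with $\cP$ the colors of $\cN$ not belonging to the other curve. The reduction of the other matrix involves no private symbols.

Choose both splittings by Proposition~\ref{prop:base}(b). Apply that statement to the vectors of $\cV_1$, and then of $\cV_2$, that are admissible for the other splitting and killed by its projection. This costs at most $m/50+1$ dimensions. Let $\eta=2^{-cm}+\PP[\max\delta_\nu>m/100\mid\Omega]$. With probability $1-O(\eta)$, we conclude:
\begin{quote}
$(*)$ In each of $\cV_1$ and $\cV_2$, the vectors admissible for both splittings map onto $\bar R^{\rho_1}\oplus\bar R^{\rho_2}$.
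\end{quote}

\emph{Step 3: removing the digits one at a time.} Let $\Psi(M)\in[0,1]$ be a function of the two cokernels modulo $2^N$. Let $\Psi_k(M)$ be its Haar average over $M+\cH_k\times\cH_k$, so that $\Psi_{N+1}=\Psi$. By Lemma~\ref{lem:schur}(a), $\Psi_k$ can be computed by the same averaging on the two Schur complements.

Suppose that $(*)$ holds. By Lemma~\ref{lem:schur}(b), the generators of $\mathcal D_k$ made from admissible vectors translate the pair of Schur complements, and these translations generate all of $(\cH_k/\cH_{k+1})^2$ in the smaller sizes. Hence the average of $\Psi_{k+1}$ over $M+\mathcal D_k$ equals $\Psi_k(M)$. With Step 1 this gives $\E\Psi_{k+1}(M)=\E\Psi_k(M)+O(\eta)$, and so
\[
\E\Psi(M)=\E\Psi_1(M)+O(N\eta).
\]
By Proposition~\ref{prop:base}(a), applied to each matrix in turn, $\E\Psi_1(M)$ is within $O(\eta)$ of the mean of $\Psi$ under $\mu_q\otimes\mu_q$. Finally, if $G/2^NG$ is killed by $2^{N-1}$, then it equals $G$. By Lemma~\ref{lem:haar}, passing to the full groups costs $O(2^{-cN})$.
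\end{proof}

\subsection{Branch degrees}

Let $d/2\le d^*\le d$. Let $\Sigma\subseteq\Sigma^+$ be sets of at most $c_0d$ primes of degree at most $d$, where $c_0=c_0(q)$ is small. Let $f^*$ be uniform among the monic squarefree polynomials of degree $d^*$ prime to $\Sigma^+$.

\begin{lemma}\label{lem:degrees}
\begin{enumerate}
\item[(a)] Let $\mathcal W$ be a set of primes of degree at most $d^*$ outside $\Sigma^+$. The number $\omega$ of factors of $f^*$ in $\mathcal W$ satisfies $\E z^\omega\ll\exp\big((z-1)\sum_{\mathcal W}|P|^{-1}\big)$ for $0<z\le2$.
\item[(b)] Two factors have the same degree $\ge e$ with probability $O(e^{-1}\log d)$.
\item[(c)] Prescribing $(f^*/P)$ for all $P\in\Sigma$ is an event of positive probability, and conditioning on it changes the law of the list of factor degrees by $O(\exp(-cd))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of choices of $f^*$ is
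\[
\gg q^{d^*}\prod_{P\in\Sigma^+}(1-|P|^{-1})\gg q^{d^*}/\log d.
\]
Indeed, the primes of degree at most $\log_qd-3$ have total degree below $d/4$, so those in $\Sigma^+$ can be sieved out exactly. The remaining primes of $\Sigma^+$ and the square factors then remove a proportion at most $c_0q^3+\sum_P|P|^{-2}+o(1)<1/2$. Part (b) follows by a union bound.

For (a) we use the usual mean value argument \cite{HT}. Let $\kappa$ be multiplicative and supported on squarefree polynomials, with $0\le\kappa(P)\le2$. Writing $\deg f=\sum_{P\mid f}\deg P$ gives
\[
d^*\sum_{\deg f=d^*}\kappa(f)\le2q^{d^*}\prod_{\deg P\le d^*}(1+\kappa(P)|P|^{-1}).
\]
Take $\kappa(P)=z$ on $\mathcal W$, $0$ on $\Sigma^+$, and $1$ elsewhere.

For (c), let $f'$ be the product of the factors of degree below $30\log d$. We have
\[
\E\exp(\deg f'/60)\ll\log d\prod_{\deg P<30\log d}(1+\sqrt d\,|P|^{-1})=\exp(o(d)).
\]
So $\deg f'\ge d^*/2$ has probability $O(\exp(-d/300))$, which is exponentially small even compared with $2^{-\#\Sigma}$. Otherwise, condition on $f'$ and on the list of degrees, and let $\chi$ be a nontrivial quadratic character supported on $\Sigma$.

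The $k$ factors of a degree $e\ge30\log d$ form a uniform $k$-subset of at least $q^e/(2e)$ primes. By Weil's bound, the $i$th power sum of the values of $\chi$ on these primes is at most $(d^3q^{e/2})^i$ in absolute value. By Newton's identities, so is the $i$th elementary symmetric function. Hence these factors contribute at most $(2d^5q^{-e/2})^k\le q^{-ek/4}$ to the mean of $\chi(f^*)$, which is thus at most $q^{-d^*/8}$. So every prescription has conditional probability $2^{-\#\Sigma}(1+O(\exp(-cd)))$, and (c) follows.
\end{proof}

Assume from now on that $\eps\le1$. Let $f=\lambda f_Sf^*$ have degree $d$, where $f_S$ is a product of at most $(2-\eps)\log d$ distinct primes of $\Sigma^+$. Choose $(\log d)^{10}\le e_1<e_2\le d^*$, and put
\[
e=\min(e_1,d^{\eps/100}),\qquad m=\lfloor\eps_1\log(e_2/e_1)\rfloor,
\]
where $\eps_1>0$ is small in terms of $\eps$ and $A_1$. By Lemma~\ref{lem:degrees} and Chernoff's bound, the following hold outside probability $O(d^{-c}+e^{-1}\log d+(e_1/e_2)^c)$, even after prescribing the symbols at $\Sigma$.
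\begin{enumerate}
\item[$(D_1)$] $f$ has at most $10\log d$ prime factors, and at least $\frac14\log d$ of odd degree.
\item[$(D_2)$] $f^*$ has at most $\frac\eps{10}\log d$ factors of degree below $e$. It has at least $(1-\frac\eps{10})\log d$ others, and these have distinct degrees.
\item[$(D_3)$] $f^*$ has more than $m$ factors with degree in $[e_1,e_2]$.
\end{enumerate}
Let $\cJ$ index the factors of $f^*$ of degree at least $e$, and let $\cI$ index the $m+1$ smallest factors in $(D_3)$.

\begin{lemma}\label{lem:defect}
Condition on a list of degrees satisfying $(D_1)$--$(D_3)$, on the factors outside $\cJ$, and on the symbols of $f^*$ at $\Sigma$. Then the symbols meeting $\cJ$ are within $O(q^{-ce})$ of uniform, and the defect relative to $\cI$ satisfies $\PP[\delta>m/100]=O(2^{-cm})$.
\end{lemma}

\begin{proof}
We have $\sum_\cJ d_i\ge d/4$, so the first assertion is Lemma~\ref{lem:symbols}. Take the symbols to be exactly uniform, and condition on those of the omitted color. Let $\sR_\cN$ be the block that defines $\delta$. It has at most $(2-\frac9{10}\eps)\log d$ indices outside $\cJ$, and $r'\ge(1-\frac\eps5)\log d$ indices in $\cJ$. It is uniform in a coset of the symmetric matrices whose block on the former indices is diagonal.

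By Lemma~\ref{lem:diag}, that smaller block has corank at most $r'$ outside probability $O(d^{-c})$. Condition on such a block. A vector with a nonzero coordinate in $\cJ$ is killed by $\sR_\cN$ with probability $2^{-\#\cN}$. Any other nonzero kernel vector must be killed by the smaller block, and is then killed by $\sR_\cN$ with probability $2^{-r'}$. Thus $\E2^\delta\le3$.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Each curve has a unique equation $y^2=\lambda f_Sf^*$ of degree $d\in\{2g+1,2g+2\}$. Here $\lambda$ is 1 or a fixed nonsquare, $f_S$ is the product of the finite points of $S$, and $f^*$ is monic. Condition on $d$ and $\lambda$, which determine the behavior at infinity. Let $\Sigma$ be the finite points of $S'\cup S''$, and let $\Sigma^+$ also include those of $S$. The remaining conditions prescribe the symbols of $f^*$ at $\Sigma$.

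For (a), take $e_1=g^{3/4}$ and $e_2=g$, so that $m\asymp\log g$. The 4-rank is the corank of $\sR$. Condition on degrees satisfying $(D_1)$--$(D_3)$ and apply Lemma~\ref{lem:defect}. Then condition on the symbols that avoid $\cI$ or involve the omitted color. Proposition~\ref{prop:base}(a), with $\cP=\cN$, gives the result.

For (b), put $K=g/(\ell+\sqrt g)$, which we may assume is large, and take $e_1=gK^{-1/2}$ and $e_2=g$. Then $2^m\le K^{1/4}$, so
\[
e_1=K^{1/2}(\ell+\sqrt g)\ge2^m(r^{A_0}+\ell+\log d).
\]
Condition on degrees satisfying $(D_1)$--$(D_3)$ and on all the factors outside $\cI$. Apply Theorem~\ref{thm:twist} for one polynomial, and average its error term by Lemma~\ref{lem:defect}. The total error is $O(K^{-c})$, and $K^{-1}\ll((\ell+1)/g)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:short}]
Fix the leading coefficient. Take $\Sigma^+=\varnothing$, $\eps=1$, $e_1=h^{1/3}$ and $e_2=h^{2/3}$. Write $[f]$ for the class of $f$. Fix a group $G$ and put $\Psi(f)=1_{\cG(f)\cong G}-\mu_q(G)$. We claim that
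\begin{equation}\label{eq:variance}
\E\,\big|\E[\Psi(f)\mid[f]]\big|=O(h^{-c}),
\end{equation}
uniformly in $G$.

Outside probability $O(h^{-c})$, property $(D_3)$ holds and each factor indexed by $\cI$ is the only one of its degree. Condition on these degrees, and write $f=\Pi f_1$. Then $\deg\Pi\le h/2$, and $P_0,\dots,P_m,f_1$ are independent. The cofactor $f_1$ is uniform in the set $\mathcal A$ of squarefree polynomials of degree $d'=d-\deg\Pi$, with the given leading coefficient and with no factor of degree in $[e_1,\max_\cI d_i]$. This set contains the irreducible ones, so $\#\mathcal A\ge q^{d'}/(2d)$.

The class of $f$ is determined by $\Pi$ and $[f_1]$. Let $f_2$ be uniform in $\mathcal A\cap[f_1]$, so that it has the same law as $f_1$. For any function $\beta$ on classes with $|\beta|\le1$, Cauchy--Schwarz gives
\[
\big|\E\,\beta([f])\Psi(f)\big|^2\le\E_{f_1,f_2}\E_\Pi\,\Psi(\Pi f_1)\Psi(\Pi f_2).
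\]

We check that $f_1$ and $f_2$ share few primes. A class in degree $d'$ has $q^{h'}$ members, where $h'\ge h/2$. Outside probability $O(1/d)$, the class of $f_1$ contains at least $q^{h'}/d^2$ members of $\mathcal A$, and no prime of degree at least $10\log d$ divides both $f_1$ and $D$. Given such an $f_1$, each of its factors $P$ of degree at least $10\log d$ divides $f_2$ with probability at most $d^2\max(|P|^{-1},q^{-h'})$. So outside probability $O(1/d)$, all common factors have degree below $10\log d$. By Lemma~\ref{lem:degrees}(a), their number is at most $(\log d)/(100A_1)$ outside probability $O(d^{-c})$, on average over the degrees of $\Pi$.

Both $\Pi f_1$ and $\Pi f_2$ have the conditional law of $f$. So $(D_1)$, $(D_2)$ and Lemma~\ref{lem:defect} apply to each of them. If $A$ is large, then $e_1\ge2^m((20\log d)^{A_0}+\log d)$. Theorem~\ref{thm:twist} now bounds the right side above by $O(h^{-c})$, on average over the degrees. This proves \eqref{eq:variance}.

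There are at most $2^k$ abelian 2-groups of order below $2^k$. Sum \eqref{eq:variance} over them with $2^k\asymp h^{c/2}$, and bound the remaining mass by Lemma~\ref{lem:haar}. The mean distance between the law on $[f]$ and $\mu_q$ is then $O(h^{-c})$ for a smaller $c$, and Markov's inequality completes the proof.
\end{proof}

\begin{proposition}\label{prop:sharp}
In the setting of Theorem~\ref{thm:local}, but without the bounds on $\#S$ and $\ell$:
\begin{enumerate}
\item[(a)] there are sets $S$ of size $\lceil(2+\eps)\log g\rceil$ and total degree $O(\log^2g)$ for which, with $S'=S''=\varnothing$, the 4-rank tends to infinity in probability;
\item[(b)] every hyperelliptic curve of genus $g$ is the only one satisfying suitable splitting conditions at $O_q(g)$ points of degree $O(\log g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Using Weil's bound, choose the primes of $S$ one at a time, of even degree $O(\log g)$ and all squares modulo each other. Let $y^2=f$ be the random curve, and let $S_0$ be the set of $P\in S$ for which $f/P$ is a square modulo $P$. By Weil's bound again, the quadratic symbols of $f/f_S$ at $S$ are asymptotically independent and uniform. So with probability tending to 1, we have $\#S_0\ge(1+\eps/3)\log g$. By Lemma~\ref{lem:degrees}, with probability tending to 1 there are at most $(1+\eps/6)\log g$ branch points outside $S$, and one of them has odd degree.

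The products $u$ of primes of $S_0$ that are squares at all these other branch points form an $\F_2$-space of dimension at least $\frac\eps6\log g$. For $u\ne1$, adjoining $\sqrt u$ gives a geometrically nontrivial \'etale double cover of $X$. Every ramification point of $X$ splits in this cover. For $P\mid u$, this is because $f/u$ is a square modulo $P$. Divisors supported on the ramification points generate $\Pic^0(X)(\F_q)[2]$ by \cite[Section 2.3]{GL}. So these quadratic characters vanish on the 2-torsion, and the 4-rank is at least $\frac\eps6\log g$.

(b) Fix $X_0$ and an odd degree of size $10\log g+O(1)$. By Weil's bound, a random prime of this degree that is unramified in $X_0$ distinguishes $X_0$ from any given other curve with probability at least $1/3$. There are at most $q^{2g+3}$ curves, so some choice of $O_q(g)$ primes distinguishes it from all of them.
\end{proof}

\end{document}
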